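\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Mn}{\mathbb M_n}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\bT}{\mathbf T}
\newcommand{\df}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

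\title{Operator algebras close to arbitrary von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every von Neumann algebra is stable, in the sense of Kadison and Kastler, among all unital norm closed operator algebras. An algebra at small distance from it is its conjugate by an invertible operator, whose distance to the identity is at most a universal multiple of the distance between the algebras. No assumption of amenability, separability or type is made. The main tools are a Tomita--Takesaki theorem for non-selfadjoint algebras and a volume functional which produces traces.
\end{abstract}

\maketitle

\section{Introduction}

In 1972, R.V. Kadison and D. Kastler \cite{KK} measured the distance $d$ between two operator algebras by the Hausdorff distance between their unit balls, and asked whether close von Neumann algebras are unitarily conjugate. E. Christensen \cite{C} showed that this holds for injective algebras. J. Roydor then asked whether one of the two algebras may be non-selfadjoint, with similarity in place of unitary conjugacy. He obtained the following answer.

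\begin{mainthm}[J. Roydor \cite{R}]\label{T:R}
Let $M\subset\B(H)$ be an injective von Neumann algebra and $A\subset\B(H)$ a unital $w^*$-closed algebra with a normal virtual diagonal $u$. If $656\|u\|\,d(A,M)<1$, then $SAS^{-1}=M$ for some $S$ with $\|S-1\|\le656\|u\|\,d(A,M)$.
\end{mainthm}

L. Dickson \cite{Di} proved a one-sided version, which embeds an injective von Neumann algebra in a $w^*$-closed algebra nearly containing it. Both results depend on averaging over $M$. In the selfadjoint problem, the first non-injective stable factors were found in \cite{CCSSWW}, and injectivity has recently been removed altogether.

\begin{mainthm}[OpenAI \cite{O1}]\label{T:KK}
For every $\eta>0$ there is $\gamma>0$ such that any two von Neumann algebras $M,N\subset\B(H)$ with $d(M,N)<\gamma$ are conjugate by a unitary $u$ with $\|u-1\|<\eta$.
\end{mainthm}

This leaves Roydor's question for general $M$: can a von Neumann algebra be deformed in a non-selfadjoint direction? We show that it cannot.

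\begin{mainthm}\label{T:main}
There are universal constants $\gamma_0,C>0$ with the following property. Let $M\subset\B(H)$ be a von Neumann algebra and $A\subset\B(H)$ a norm closed algebra containing the identity. If $d(A,M)<\gamma_0$, there is an invertible $S\in\B(H)$ such that
$$SAS^{-1}=M\quad\text{and}\quad\|S-1\|\le C\,d(A,M).$$
\end{mainthm}

Thus the linear estimate of Theorem \ref{T:R} survives without injectivity, virtual diagonal or $w^*$-closedness. Our proof uses Theorem \ref{T:KK}. It also uses the solution of Kadison's similarity problem \cite{O2}, but only to pass from $d$ to matrix norms. What has to be constructed is an involution on $A$. There are three steps.
\begin{enumerate}[Step 1]
\item Approximate adjoints in $A$ simultaneously in operator norm and in the two $L^2$-norms of a suitable state.
\item Develop modular theory for $A$, and move $A$ so that it is invariant under the modular group of $M$.
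\item Treat the case where $M$ is finite.
\end{enumerate}
Haagerup's reduction method then gives a similarity, and a doubling argument gives the linear bound.

This outline follows \cite{O1}, as do the preparation and the reductions of Section \ref{S:pre} (see also \cite{CCSSWW}). But in \cite{O1} both algebras come with a modular theory and with unitary groups, whereas $A$ has neither. The modular operator that we attach to $A$ is at first only sectorial. We bound its imaginary powers by a tensor power trick. We then show that they normalize $A$ by a weak type $(1,1)$ inequality and a periodicity argument in the style of Carlson's theorem. In Step 3, we define the volume of a Hilbert metric by a formula of Szeg\H o type. At an extremal metric, the derivative of the volume is a trace on a $C^*$-algebra generated by a copy of $A$. An ergodic argument in the resulting finite von Neumann algebra gives the involution.

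\section{Preliminaries}\label{S:pre}

\subsection{Perturbation theory}
Algebras are norm closed and contain $1=I_H$, and homomorphisms are unital. We write $X\subseteq^\eps Y$ if every contraction of $X$ is at distance at most $\eps$ from $Y$, and $X\subseteq^\eps_{cb}Y$ if this holds at all matrix levels. We often use Riesz's lemma: closed subspaces with $X\subset Y\subseteq^{1/2}X$ are equal.

The notations $a\lesssim b$ and $O(b)$ refer to universal constants. The parameter $\eps>0$ is always smaller than a suitable universal constant, and $o(1)$ denotes a quantity bounded by a universal function of $\eps$ tending to $0$ with $\eps$. Two operators are \emph{near} each other if their distance is $O(\eps)$. A matrix is \emph{near} $X$ if it is near a matrix over $X$.

An algebra $A$ is \emph{$\eps$-selfadjoint} if $A^*\subseteq_{cb}^\eps A$. We call $(A,M)$ an \emph{$\eps$-pair} if $M$ is a $C^*$-algebra and $A\subseteq^\eps_{cb}M\subseteq^\eps_{cb}A$. In that case $A$ is $3\eps$-selfadjoint. An \emph{$A$-subspace} of $H^n$ is the range of an idempotent of $\Mn(A)$, and $P_W$ is the orthogonal projection onto $W$. If $W$ is the graph of $x$, then $P_W$ and the idempotents $e$ with range $W$ have the form
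\begin{equation}\label{graph}
P_W=\begin{pmatrix}1\\x\end{pmatrix}(1+x^*x)^{-1}\begin{pmatrix}1&x^*\end{pmatrix},\qquad
e=\begin{pmatrix}1-sx&s\\x(1-sx)&xs\end{pmatrix}.
\end{equation}
The use of such idempotents in place of functional calculus is borrowed from J.A. Gifford \cite{G}.

\begin{lemma}\label{L:graph}
Let $A$ be $\eps$-selfadjoint.
\begin{enumerate}[(i)]
\item Every $A$-subspace $W$ is the range of an idempotent over $A$ near $P_W$.
\item A matrix over $A$ which is bounded below has a left inverse over $A$.
\item If $\sigma:A\to\B(K)$ is a homomorphism and $z\in\B(K)$, then
$\operatorname{dist}(z,\sigma(A)')\lesssim\|[z,\sigma(\cdot)]\|_{cb}$.
\item The closed image of $A$ under a $*$-representation of $C^*(A)$ is $O(\eps)$-selfadjoint. Likewise, $*$-representations of $C^*(A\cup M)$ take an $\eps$-pair $(A,M)$ to $O(\eps)$-pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose first that $W=\ran e$ with $\|e\|\le3$. Since $(e+e^*-1)^2\ge1$, the projection $P_W=e(e+e^*-1)^{-1}$ is near some $y$ over $A$. Then $e'=e+ey(1-e)$ is an idempotent with range $W$, and $e'-P_W=e(y-P_W)(1-e)$.

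This applies to the graph of $2^{-k}x$ for large $k$. Conjugating $e'$ by $\operatorname{diag}(1,2)$ gives an idempotent of norm at most $3$ onto the graph of $2^{1-k}x$. By induction, (i) holds for all graphs.

Finally, let $W=\ran f$ for any idempotent $f$. Let $h_t$ be the $(1,1)$ entry of the idempotent just found for the graph of $t(1-f)$. Then $h_tf=f$ and $\|(1-f)h_t\|\le2/t$. For large $t$, $h_t$ is near $P_W$, and $fh_t$ is the required idempotent.

(ii) For the graph of $tx$ with $t$ large, the entry $1-stx$ has norm less than $1$.

(iii) The functionals $\omega(z)=\sum_i\langle[z,\sigma(a_i)]\xi_i,\eta_i\rangle$ are dense in the preannihilator of $\sigma(A)'$. Write $\omega(z)=\langle z^{(n)}\xi,\eta\rangle$, where $\xi=(\xi_i,\sigma(a_i)\xi_i)_i$ and $\eta=(-\sigma(a_i)^*\eta_i,\eta_i)_i$. There is an idempotent $e$ over $A$ with $\xi\in\ran\sigma(e)$ and $\eta\perp\ran\sigma(e)$. We may replace $(\xi,\eta,e)$ by $(g\xi,g^{*-1}\eta,geg^{-1})$ with $g\in GL_n(\C)$, and the infimum of $\|g\xi\|\|g^{*-1}\eta\|$ is the trace norm $\|\omega\|$. By (i) we may then assume $\|e\|\le2$. It remains to note that $\omega(z)=\langle[z^{(n)},\sigma(e)]\xi,\eta\rangle$.

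(iv) Let $P$ be the graph projection of a matrix $x$ over $A$. By (i), $\pi(P)$ is near $\pi(A)^*$, and near $\pi(M)$ in the case of a pair. If $\|\pi(x)\|\le1$, the same follows for $\pi(x)=\pi(P)_{21}\pi(P)_{11}^{-1}$. Contractions over $\pi(M)$ lift to contractions over $M$, which gives the other near inclusion.
\end{proof}

\begin{lemma}\label{L:cb}
If $M$ is a $C^*$-algebra and $d(A,M)\le\eps$, then $(A,M)$ is an $O(\eps)$-pair.
\end{lemma}

\begin{proof}
By \cite{O2}, bounded homomorphisms from $C^*$-algebras to $\B(K)$ are similar to $*$-homomorphisms. Hence, by G. Pisier's theorem \cite{Pi}, every contraction over $M$ factors as $\alpha_0D_1\alpha_1\cdots D_\ell\alpha_\ell$, with scalar matrices $\alpha_i$ and diagonal matrices $D_i$ over $M$, the product of the norms being at most $K$. The constants $\ell,K$ are universal, as one sees by taking direct sums. Approximating the diagonal entries, as in \cite{CSSW}, gives $M\subseteq_{cb}^{\eps'}A$ with $\eps\le\eps'\lesssim\eps$.

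Let $c_n$ be the best constant in $\Mn(A)\subseteq^{c_n}\Mn(M)$. Then $c_1\le\eps$ and $c_{2n}\le2c_n$. If $c_n\le1/4$, every contraction of $\Mn(A)$ is within $1/2$ of an element of $\Mn(A)$ at distance at most $2\eps'$ from $\Mn(M)$. So $c_n\le2\eps'+c_n/2$. By induction, $c_{2^k}\le4\eps'$ for all $k$.
\end{proof}

\subsection{Linear maps and reduction to factors}
Put
$$s(A,M)=\inf\{\|S-1\|:SAS^{-1}=M\}.$$
In this subsection, $\eta$ is smaller than a suitable universal constant.

\begin{lemma}\label{L:basic}
Let $(A,M)$ be an $\eps$-pair. Then $(A',M')$ and $(A'',M'')$ are $O(\eps)$-pairs. If $M$ is a von Neumann algebra, the following also hold.
\begin{enumerate}[(i)]
\item $A=A''$.
\item If there is a linear map $\Phi$ from $M$ to $A$, or from $A$ to $M$, with $\|\Phi-\id\|_{cb}\le\eta$, then $s(A,M)\lesssim\eta$.
\item If $Q\subset M$ is a finite hyperfinite von Neumann algebra with separable predual, there is $S=1+O(\eps)$ in the $w^*$-closed algebra generated by $A\cup Q$ such that $Q\subset SAS^{-1}$.
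\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{L:graph}(iii) for the amplifications of $A$ and $M$, and (i) follows by Riesz's lemma.

(ii) By Riesz's lemma $\Phi$ is bijective, so we may take $\Phi:M\to A$. The product $m(x,y)=\Phi^{-1}(\Phi(x)\Phi(y))$ is within $O(\eta)$ of that of $M$ in cb-norm. By \cite[Proposition 3.2]{RR}, there is a linear isomorphism $\Psi$ of $M$ with $\Psi(m(x,y))=\Psi(x)\Psi(y)$ and $\|\Psi-\id\|_{cb}\lesssim\eta$. So $\pi=\Phi\Psi^{-1}$ is an algebra isomorphism. Apply Lemma \ref{L:graph}(iii) to $M$, $\sigma=\id\oplus\pi$ and the matrix unit $z=e_{12}$. This gives an intertwiner $S=1+O(\eta)$.

(iii) This is a case of Dickson's theorem \cite{Di}, and we recall a proof. A finite dimensional $C^*$-subalgebra of $Q$ is parametrized as $x=r\alpha(x)r^*$, where $r$ is a contractive row of matrix units and $\alpha$ is a scalar matrix $*$-representation. Approximating $r$ and $r^*$ gives a linear map into $A$ which is $O(\eps)$-close to the inclusion in cb-norm. Compose with conditional expectations and take a point-$w^*$ cluster point to get such a map on $Q$. Take its normal part and make it unital. By \cite[Theorem 3.2]{R}, it is $O(\eps)$-close to a normal homomorphism into $A$, which \cite[Proposition 4.1]{R} implements as required.
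\end{proof}

\begin{lemma}\label{L:factors}
Suppose that $s<\eta$ for all $O(\eps)$-pairs whose second member is a factor on a separable Hilbert space. Then $s(A,M)\lesssim\eta+\eps$ for every $\eps$-pair in which $M$ is a von Neumann algebra. The same holds within the class of finite algebras.
\end{lemma}

\begin{proof}
Separable subsets of $A$ and $M$ are contained in a norm separable $2\eps$-pair $(A_0,M_0)$ with $A_0\subset A$ and $M_0\subset M$.

Let $H$ be separable. By Lemma \ref{L:basic}(iii) for $(A',M')$, we may assume that $A$ commutes with the center of $M$. Take $M_0$ $w^*$-dense in $M$, and disintegrate $C^*(A_0\cup M_0)$ over this center into representations $\pi_t$. For almost every $t$, $(\pi_t(A_0)'',\pi_t(M_0)'')$ is an $O(\eps)$-pair whose second member is a factor. The conditions $\|S_t-1\|\le\eta$ and $S_t\pi_t(A_0)S_t^{-1}\subset\pi_t(M_0)''$ are Borel in $(t,S_t)$. A measurable selection gives $S$ with $SA_0''S^{-1}\subset M$. By Riesz's lemma, $A_0''=A$ and $SAS^{-1}=M$.

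For general $H$, let $H_0$ be a separable subspace which reduces $C^*(A_0\cup M_0)$ and on which this algebra acts faithfully. The von Neumann algebra $(M_0|_{H_0})''$ is isomorphic to a central summand of $M_0''\subset M$. So the separable case gives a linear map $\Phi_0:A_0\to M$ with $\|\Phi_0\|_{cb}\le2$, such that $x\mapsto(\Phi_0(x)-x)|_{H_0}$ has cb-norm $O(\eta+\eps)$. Take a point-$w^*$ cluster point as $(A_0,M_0,H_0)$ increases, and use Lemma \ref{L:basic}(ii).
\end{proof}

\subsection{Standard position}
Let $M$ be a factor with separable predual, acting on $H=L^2(M,\phi)$ for a faithful normal state $\phi$. Denote by $\xi,J,\Delta$ the cyclic vector and the modular objects, and extend $\phi$ to $\B(H)$ as the vector state of $\xi$. A pair $(A,M)$ is in \emph{standard position} if there is a hyperfinite II$_1$ factor $R$ in the centralizer $M_\phi$ such that
$$R'\cap M=\C,\qquad R\subset A,\qquad JRJ\subset A'.$$
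Averaging over $R$ and Riesz's lemma then give $R'\cap A=\C$.

\begin{lemma}\label{L:standard}
Let $(A,M)$ be an $\eps$-pair, where $M$ is a factor on a separable space. There is an $O(\eps)$-pair $(A_1,M_1)$ in standard position such that $s(A_1,M_1)<\eta$ implies $s(A,M)\lesssim\eta+\eps$. If $M$ is of type \textup{II}$_1$, one can take $M_1\cong M$.
\end{lemma}

\begin{proof}
A II$_1$ factor with separable predual contains an irreducible hyperfinite II$_1$ subfactor \cite{Po}. In the other cases, tensor the pair with a $w^*$-dense UHF subalgebra of the hyperfinite III$_1$ factor $R_\infty$ and take bicommutants. The factor $M\bar\otimes R_\infty$ has trivial bicentralizer \cite{Ma}, so it contains an irreducible hyperfinite II$_1$ subfactor with normal expectation \cite{H2}. This provides $R$ and $\phi$.

The standard representation is the restriction of an amplification to a projection $p$ of its commutant. Some idempotent near $p$ commutes with the amplification of $A$. After a similarity $1+O(\eps)$, $p$ itself does, and we restrict the pair to its range. Now apply Lemma \ref{L:basic}(iii) to $R\subset M$, and then to $JRJ\subset M'$. The second similarity commutes with $R$, so the resulting pair is in standard position.

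A linear map cb-close to the identity descends through each operation. For the restriction, this is because it is completely isometric on $M$. For the tensor product, use a slice map. Lemma \ref{L:basic}(ii) concludes.
\end{proof}

\section{Approximate adjoints}\label{S:L2}

This section carries out Step 1. Let $\D$ be a von Neumann algebra with a normal state $\phi$, and $R\subset\D$ a hyperfinite II$_1$ factor centralizing $\phi$. Let $A\subset\D$ be a $w^*$-closed $\eps$-selfadjoint algebra with $R\subset A$ and $R'\cap A=\C$. In standard position this holds for $A$, $A^*$ and $M$, with $\D=(JRJ)'$. Put
$$|x|_c=\phi(x^*x)^{1/2},\qquad|x|_r=\phi(xx^*)^{1/2}.$$
Fix increasing finite groups $\Gamma_k$ of unitaries, containing the scalar $i$ and generating $R$. Let $E_k$ be the average of $\Ad u$ over $u\in\Gamma_k$. Let $E:\D\to R'\cap\D$ be the point-$w^*$ limit of $E_k$ along a fixed free ultrafilter. Thus $E(A)=\C$.

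\begin{lemma}\label{L:gram}
For every column $x$ over $A$, $\|E(x^*x)-\phi(x^*x)\|\lesssim\eps\,\phi(x^*x)$.
\end{lemma}

\begin{proof}
We may assume that $X=E(x^*x)$ has norm $1$. It is a strong limit of convex combinations $Y$ of the $E_k(x^*x)$. Each $Y$ equals $y^*y$ for a column $y$ over $A$, so $(1+Y)^{-1}$ is near $A$ by Lemma \ref{L:graph}(i). Hence $(1+X)^{-1}$ is near $A$. Applying $E$, we see that it is near a scalar. So $X$ is near $\phi(X)=\phi(x^*x)$.
\end{proof}

The next proof adapts the truncation method of U. Haagerup and M. Musat \cite{HM}. For two von Neumann algebras, a comparison of $L^2$-norms of this kind appears in \cite{O1}.

\begin{lemma}\label{L:sim}
There is $\delta=O(\sqrt\eps)$ with the following property. Let $Y\subset\D$ be a $w^*$-closed algebra containing $R$, with $A\subseteq_{cb}^\eps Y$. For every $x\in A$ there is $y\in Y$ such that
$$\|x-y\|\le\delta\|x\|,\qquad|x-y|_c\le\delta|x|_c,\qquad|x-y|_r\le\delta|x|_r.$$
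\end{lemma}

\begin{proof}
Let $\|x\|\le1$, $|x|_c\le\alpha$ and $|x|_r\le\beta$, with $\alpha,\beta\in(0,1]$. Passing to adjoints if necessary, assume $\alpha\le\beta$. By $w^*$-compactness it suffices to obtain errors $O(\sqrt\eps)$, $O(\sqrt\eps\alpha)$ and $O(\sqrt\eps\beta)$. The existence of such an approximant passes to bounded $w^*$-limits of $x$.

We first reduce to the case where, for some $n$,
\begin{equation}\label{normE}
\|x\|\lesssim1,\qquad\|E_n(x^*x)\|\lesssim\alpha^2,\qquad\|E_n(xx^*)\|\lesssim\beta^2.
\end{equation}
Write $\alpha^{-2}E_k(x^*x)=c^*c$, with $c$ a column over $A$. Take the $(1,1)$ entry of the idempotent given by Lemma \ref{L:graph}(i) for the graph of $c$, and apply $E_k$ to it. We get $h_k\in A\cap\Gamma_k'$ near $(1+c^*c)^{-1}$, with $\|ch_k\|\le2$. The $w^*$-ultralimit of $h_k$ is a scalar, of modulus at least $1/3$ by Jensen's inequality. Construct $h_l'$ in the same way from $xx^*$ and $\beta$. Each $h_l'xh_k$ satisfies \eqref{normE}, and the iterated limit of these elements is $x$ times a scalar of modulus at least $1/9$. So we may assume \eqref{normE}.

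Let $m=\lceil\beta^{-2}\rceil$ and $p=\lceil\beta^2/\alpha^2\rceil$. For $\iota=(a,j)$ with $a\le p$ and $j\le m$, let $u_\iota,v_\iota$ be independent and uniform in $\Gamma_n$. Put $x_\iota=u_\iota xv_\iota$, and let $X$ be the column with entries $X_a=\sum_jx_{(a,j)}$. We have
$$\Big\|\sum_\iota\Ex\,x_\iota^*x_\iota\Big\|\lesssim1,\qquad\Big\|\sum_j\Ex\,x_{(a,j)}x_{(a,j)}^*\Big\|\lesssim1,$$
and these bounds persist if we condition on a single $v_\iota$. In a moment of order four, the random phases cancel every term in which the starred indices are not paired with the unstarred ones. The remaining pairings give
$$\|\Ex[(X^*X)^2\mid v_\iota]\|\lesssim1,\qquad\|\Ex\,((XX^*)^2)_{aa}\|\lesssim1.$$
Put $X'=X(1+\eps X^*X)^{-1}$. Then $|X-X'|^2\le\eps(X^*X)^2$, and similarly for the adjoints. Also $\sqrt\eps X'$ is an entry of a graph projection, so $X'$ is within $O(\sqrt\eps)$ of a column over $Y$. Subtracting that column from $X$ gives a random column $Z$ with
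$$\|\Ex[Z^*Z\mid v_\iota]\|\lesssim\eps,\qquad\|\Ex\,Z_aZ_a^*\|\lesssim\eps.$$
The elements $z_\iota=\Ex(u_\iota^*Z_av_\iota^*)$ belong to $x+Y$, and $\|z_\iota\|^2\le\|\Ex\,v_\iota Z^*Zv_\iota^*\|\lesssim\eps$.

For each of the seminorms $|\cdot|_c$ and $|\cdot|_r$, the maps $z\mapsto u_\iota zv_\iota$ are isometries into the corresponding $L^2$-space of random elements, with orthogonal ranges. Bessel's inequality gives $\sum_\iota|z_\iota|_c^2\lesssim\eps$ and $\sum_j|z_{(a,j)}|_r^2\lesssim\eps$. Hence the average $z$ of all the $z_\iota$ satisfies $|z|_c^2\lesssim\eps\alpha^2$ and $|z|_r^2\lesssim\eps\beta^2$. Take $y=x-z$.
\end{proof}

We fix such a $\delta\ge\sqrt\eps$. For $x\in A$, we denote by $x^\dagger\in A$ the adjoint of an approximant given by the lemma for $Y=A^*$. The following weak type inequality will replace spectral projections in Section \ref{S:mod}.

\begin{lemma}\label{L:weak}
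For $y\in A$ and $\lambda,t>0$, put
$$\omega_y(x)=\phi(xy)+\lambda\phi(yx),\qquad a_t=\phi\Big(\frac{y^*y}{t^2+y^*y}\Big)+\lambda\phi\Big(\frac{yy^*}{t^2+yy^*}\Big).$$
Then $t\,a_t\lesssim\|\omega_y|_A\|$.
\end{lemma}

\begin{proof}
We may assume $t=1$ and $a=a_1>0$. On $\mathbb M_2(\D)$, put $\psi(z)=\phi(z_{11})+\lambda\phi(z_{22})$ and $|z|_\psi^2=\psi(z^*z+zz^*)$. Let $P$ be the graph projection of $y$ and $p=\operatorname{diag}(1,0)$. Then $|P-p|_\psi^2=2a$.

Let $e=P+n$ be an idempotent over $A$ onto the graph, with $\|n\|\le1/10$. Note that $n=Pn(1-P)$. Lemma \ref{L:sim}, applied to the entries of $e-p$, gives $d$ with $e^*+d\in\mathbb M_2(A)$, $\|d\|\lesssim\delta$ and $|d|_\psi\le\delta|e-p|_\psi$. Consider the idempotent
$$e+e(e^*+d)(1-e)=P+n',\qquad n'=-nn^*n+ed(1-e).$$
We have $\|n'\|\le1/10$. Writing $e=p+(e-p)$ and using that $p$ centralizes $\psi$, we find $|ed(1-e)|_\psi\lesssim\delta|e-p|_\psi$. Therefore $|n'|_\psi\le\frac12|n|_\psi+O(\delta\sqrt a)$. After finitely many iterations, $|n|_\psi\lesssim\delta\sqrt a$.

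With $s$ as in \eqref{graph}, $\omega_y(s)=a-\phi(n_{11})+\lambda\phi(n_{22})$. Since $n=n(1-P)=Pn$, the Cauchy--Schwarz inequality bounds each of the last two terms by $\sqrt a\,|n|_\psi$. So $|\omega_y(s)|\ge a/2$, while $\|s\|\le2$.
\end{proof}

\section{Tomita's theorem revisited}\label{S:mod}

The result of this section is Step 2.

\begin{theorem}\label{T:mod}
Let $(A,M)$ be an $\eps$-pair in standard position. There is $S=1+o(1)$, commuting with $R$ and $JRJ$, such that $SAS^{-1}$ is invariant under $\Ad\Delta^{it}$ for all real $t$. If $\phi$ is a trace on $M$, it is also a trace on $SAS^{-1}$.
\end{theorem}

\subsection{The modular operator of $A$}
Lemma \ref{L:sim} applies to the near inclusions of $M$ in $A$ and $A^*$, and of $M'$ in $A'$. It shows that $A\xi$, $A^*\xi$ and $A'\xi$ are dense in $H$.

The map $x\xi\mapsto x^*\xi$, $x\in A$, is well defined and closable. Indeed, suppose that $x_n\xi\to0$ and $x_n^*\xi\to\eta$. The approximants $y_n\in M$ of Lemma \ref{L:sim} satisfy $y_n\xi\to0$, so the bounded sequence $y_n^*\xi$ tends weakly to $0$. Hence $\|\eta\|\le\delta\|\eta\|$. By symmetry, the closure $\zeta\mapsto\zeta^\sharp$ is injective. Let $\G$ be its domain, with the graph norm, and put
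$$[\zeta,\eta]=\langle\eta,\zeta^\sharp\rangle\qquad(\zeta\in\G,\ \eta\in H).$$
This form is bilinear, and $[x\xi,y\xi]=\phi(xy)$.

For $\lambda\ne0$ with $|\arg\lambda|\le3\pi/4$, define on $\G$
\begin{gather*}
b_\lambda(\zeta,\theta)=[\zeta,\theta]+\lambda[\theta,\zeta],\\
\|\zeta\|_\lambda'=(\|\zeta^\sharp\|^2+|\lambda|\|\zeta\|^2)^{1/2},\qquad
\|\theta\|_\lambda=(\|\theta\|^2+|\lambda|\|\theta^\sharp\|^2)^{1/2}.
\end{gather*}
We have $|b_\lambda(\zeta,\theta)|\le\|\zeta\|'_\lambda\|\theta\|_\lambda$. Moreover $\phi(xx^\dagger)=(1+O(\delta))|x|_r^2$ and $\phi(x^\dagger x)=(1+O(\delta))|x|_c^2$. So the reverse inequality holds, up to a constant, at $(x\xi,x^\dagger\xi)$ and at $(x^\dagger\xi,x\xi)$. Thus, with universal constants,
\begin{equation}\label{dual}
b_\lambda\ \text{identifies }(\G,\|\cdot\|_\lambda')\text{ with the dual of }(\G,\|\cdot\|_\lambda).
\end{equation}

Define an operator $D$ on $H$ by declaring that $D\zeta=\eta$ if $\zeta\in\G$ and $[\zeta,\theta]=[\theta,\eta]$ for all $\theta\in\G$. For $A=M$ this is $\Delta$. The operator $D$ is injective, fixes $\xi$, and commutes with $R$ and $JRJ$. The equation $(\lambda+D)\zeta=\eta$ reads $b_\lambda(\zeta,\cdot)=[\cdot,\eta]$. By \eqref{dual}, it has a unique solution, and
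\begin{equation}\label{res}
\|(\lambda+D)^{-1}\eta\|_\lambda'\lesssim|\lambda|^{-1/2}\|\eta\|.
\end{equation}
So $D$ is sectorial of angle at most $\pi/4$. In particular it has dense domain, dense range and complex powers $D^z$ (see \cite{Ha}).

\begin{proposition}\label{P:bip}
$\|D^{it}\|\le1+O(\eps)$ for all real $t$.
\end{proposition}

\begin{proof}
We apply \eqref{dual} to long words, on which $D$ acts as a tensor power.

Fix $n\ge2$. For $k=(k_1,\dots,k_{n-1})$, let $u_j\in\Gamma_{k_j}$ be independent and uniform. Consider uniformly bounded families, indexed by $k$, of $\D$-valued functions of $(u_j)$. Extend $\phi$ to these by taking the expectation, and then the ultralimits in $k_1,k_2,\dots$ in this order. Let $\mathbf A$ be the algebra of $A$-valued families, and $\mathbf G$ its completion for $|\cdot|_c+|\cdot|_r$. The form $[X,Y]=\phi(XY)$ extends to $\mathbf G$. Lemma \ref{L:sim}, applied pointwise, shows that \eqref{dual} holds for $\mathbf G$.

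Put $\Pi(x_1,\dots,x_n)=x_1u_1x_2\cdots u_{n-1}x_n$. For each of the two seminorms,
\begin{equation}\label{word}
|\Pi(x_1,\dots,x_n)|=(1+O(\eps))^n\,|x_1|\cdots|x_n|.
\end{equation}
This follows by induction on taking the limit in $k_1$. For $|\cdot|_c$ one applies Lemma \ref{L:gram} to $x_1$. For $|\cdot|_r$ one applies it in $A^*$, to the column of values of $(x_2u_2\cdots x_n)^*$. So $\Pi$ extends to a bounded multilinear map $\G^n\to\mathbf G$.

If $\zeta_j$ and $D\zeta_j$ belong to $\G$, we claim that
\begin{equation}\label{wordD}
[\Pi(\zeta_1,\dots,\zeta_n),Y]=[Y,\Pi(D\zeta_1,\dots,D\zeta_n)]\qquad(Y\in\mathbf A).
\end{equation}
Approximate $\zeta_j$ and $D\zeta_j$ in $\G$ by $x_j\xi$ and $x_j'\xi$, within $\eta_j\le1$ and $\eta_j'\le1$. Then
\begin{equation}\label{move}
|\phi(x_jy)-\phi(yx_j')|\le\eta_j|y|_c+\eta_j'|y|_r\qquad(y\in A).
\end{equation}
In $\phi(\Pi(x_1,\dots,x_n)Y)$, move the letters one at a time from the left end to the right end. Moving $u_j$ costs nothing. By \eqref{word}, the cost of moving $x_j$ is at most
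$$\eta_j\|x_{j+1}\|\cdots\|x_n\|+\eta_j'\|x_1'\|\cdots\|x_{j-1}'\|$$
times a constant independent of the approximants. This is as small as we wish if we choose $x_n,\dots,x_1$ in this order and $x_1',\dots,x_n'$ in this order. This proves \eqref{wordD}.

Let $\zeta=e^{-(\log D)^2/m}\eta$ with $m\ge1$ and $\eta\in H$. Such vectors are dense. The function $\zeta(z)=D^z\zeta$ is entire with values in $\G$. Say that a function has \emph{type} $\kappa$ if, on each vertical strip, its norm is at most a constant times $e^{\kappa|\Im z|}$. By the Dunford integral, $\zeta(\cdot)$ has type $\pi/4$. By \eqref{res}, its types in $H$ and in $\G$ are the same.

Suppose that $w(z)=\Pi(\zeta(z),\dots,\zeta(z))$ has type $\pi/2$. Let $r(\lambda)\in\mathbf G$ solve $b_\lambda(r(\lambda),\cdot)=\lambda[\cdot,w(0)]$. It is analytic in $\lambda$, and $|r(\lambda)|_c\lesssim|w(0)|_c$. By \eqref{wordD}, $[w(z),Y]=[Y,w(z+1)]$. It follows that $r(\lambda)=\lambda(w(-1)-r'(\lambda))$, where $r'$ is the solution associated with $w(-1)$. Thus
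$$|r(\lambda)|_c\lesssim\min(|w(0)|_c,|\lambda||w(-1)|_c).$$
For $\lambda>0$ and $0<\sigma<1$ we have
$$r(\lambda)=\frac1{2i}\int_{\Re z=\sigma}\frac{\lambda^zw(-z)}{\sin\pi z}\,dz.$$
Indeed, $b_\lambda(\cdot,Y)$ maps the right side to the difference of the integrals of $\lambda^{z+1}[Y,w(-z)]/(2i\sin\pi z)$ over $\Re z=\sigma$ and $\Re z=\sigma-1$. By the residue theorem this is $\lambda[Y,w(0)]$. Mellin inversion gives
$$w(-z)=\frac{\sin\pi z}\pi\int_0^\infty\lambda^{-z-1}r(\lambda)\,d\lambda\qquad(\Re z=\sigma).$$
Rotating the ray of integration by $\pm3\pi/4$, we obtain
\begin{equation}\label{moment}
|w(-z)|_c\lesssim\frac{e^{\pi|\Im z|/4}}{\sigma(1-\sigma)}\,|w(0)|_c^{1-\sigma}|w(-1)|_c^\sigma.
\end{equation}
The same applies to the real translates of $w$. By \eqref{word}, if $\zeta(\cdot)$ has type $\pi/(2n)$, it therefore has type $\pi/(4n)$. By induction, \eqref{moment} holds whenever $n$ is a power of $2$. Take $n$-th roots and let $n\to\infty$:
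$$\|\zeta(-z)\|\le(1+O(\eps))\|\zeta\|^{1-\sigma}\|\zeta(-1)\|^\sigma.$$
Letting $\sigma\to0$ proves the estimate on a dense set. This suffices because $D^{it}$ is closed.
\end{proof}

Thus $U_t=D^{it}$ is a bounded strongly continuous group, and $D$ is similar to a positive selfadjoint operator.

\subsection{The modular group of $A$}
Tomita's classical lemma says that $(\lambda+\Delta)^{-1}M'\xi\subset M\xi$. We prove a version with a logarithmic loss.

\begin{lemma}\label{L:tomita}
Let $b\in A'$ be a contraction, $\lambda>0$ and $\zeta=\sqrt\lambda(\lambda+D)^{-1}b\xi$. For $0<\eta\le1/2$ there is $x\in A$ with
$$\|x\|\lesssim\log((1+\lambda)/\eta),\qquad\|x\xi-\zeta\|_\lambda'\lesssim\eta.$$
\end{lemma}

\begin{proof}
Let $y\in A$. As $b$ commutes with $y$, we have $b^*|y|^2b\le|y|^2$, hence $b^*|y|b\le|y|$ by Heinz's inequality. In the notation of Lemma \ref{L:weak},
$$|b_\lambda(\zeta,y\xi)|=\sqrt\lambda\,|\langle yb\xi,\xi\rangle|\le\phi(|y|)+\lambda\phi(|y^*|)=\frac2\pi\int_0^\infty a_t\,dt.$$
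Put $\nu=\|y\xi\|_\lambda$. We have $a_t\lesssim\min(1+\lambda,\|\omega_y|_A\|/t,\nu^2/t^2)$. Cutting the integral at $\eta\nu/(1+\lambda)$ and $\nu/\eta$ gives
$$|b_\lambda(\zeta,y\xi)|\lesssim\eta\nu+\log((1+\lambda)/\eta)\,\|\omega_y|_A\|.$$
Since $\omega_y(x)=b_\lambda(x\xi,y\xi)$, the result follows from \eqref{dual} and the Hahn--Banach theorem.
\end{proof}

\begin{proposition}\label{P:tomita}
$U_tAU_{-t}=A$ for all real $t$.
\end{proposition}

\begin{proof}
Let $g(s)=e^{-(\log s)^2}$, and let $\T$ be the span of the vectors $D^zg(D)b\xi$, for $z\in\C$ and $b\in A'$. It contains $\xi$. Both $\T$ and $(1+D)\T$ are dense in $H$. So $\T$ is dense in $\G$ by \eqref{dual}, and $\T^\sharp$ is dense in $H$.

Put $G_z(r)=e^{(z+1/2)r-r^2}$. Taking Fourier transforms, one checks that
$$s^zg(s)=\int_{\mathbb R}\frac{G_z(r+i\pi)+G_z(r-i\pi)}{2\pi}\,\frac{e^{r/2}}{e^r+s}\,dr\qquad(s>0).$$
We integrate Lemma \ref{L:tomita} against this Gaussian kernel. For $\zeta\in\T$, $z$ in a vertical strip and $\Lambda=e^{\pi|\Im z|}$, we get a sequence $(x^j)_{j\ge1}$ in $A$ with
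\begin{equation}\label{fast}
\|x^j\|\le K\Lambda j,\qquad\|x^j\xi-D^z\zeta\|_\G\le K\Lambda2^{-j}.
\end{equation}
Here $K$ depends on $\zeta$ and the strip. In the rest of this proof, implicit constants may do so too.

Let $\zeta_0,\zeta_1\in\T$ have such sequences $x_0^j,x_1^j$, for $z=0$. We claim that $(x_0^jx_1^j)^*\xi$ converges. Put $d_l=x_l^{j+1}-x_l^j$. Clearly $|d_0x_1^{j+1}|_r=O(j2^{-j})$. By \eqref{move}, we can move $x_0^j$ to the right end in $\phi(x_0^jd_1y)$, which gives $|\phi(x_0^jd_1y)|=O(j2^{-j})\|y\|$ for $y\in A$. For $y=(x_0^jd_1)^\dagger$ this yields $|x_0^jd_1|_r^2=O(j^32^{-j})$, and the claim follows. The same estimates show that the limit does not depend on the sequences. So
$$\mu(\zeta_0,\zeta_1,\eta)=\lim_j\langle x_0^jx_1^j\eta,\xi\rangle$$
is a trilinear form on $\T\times\T\times H$, continuous in $\eta$. For $\zeta_2\in\T$ it equals $\lim_j\phi(x_0^jx_1^jx_2^j)$, and \eqref{move} gives
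\begin{equation}\label{cyc}
\mu(\zeta_0,\zeta_1,\zeta_2)=\mu(\zeta_1,\zeta_2,D\zeta_0).
\end{equation}

By \eqref{cyc}, $\mu(D^{z_0}\zeta_0,D^{z_1}\zeta_1,D^{z_2}\zeta_2)$ is separately holomorphic, hence holomorphic, and its restriction $F(z)$ to the diagonal has period $1$. To estimate $F(z)$, use \eqref{fast} for the three vectors $D^z\zeta_l$. As above, consecutive terms of $\phi(x_0^jx_1^jx_2^j)$ differ by $O(\Lambda^3j^22^{-j})$. The vectors $D^z\zeta_l$ are bounded in $\G$ on vertical strips, by Proposition \ref{P:bip}. Taking $j=1+\lceil4\log_2\Lambda\rceil$, we get
$$|F(z)|\le|x_0^j|_r\|x_1^j\||x_2^j|_c+O(1)=O\big((1+|\Im z|)e^{\pi|\Im z|}\big).$$
A $1$-periodic entire function with this growth is constant. Thus $\mu$ is invariant under $U_t$, and so is $[\zeta_0,\eta]=\mu(\zeta_0,\xi,\eta)$.

Every $b\in A'$ satisfies
\begin{equation}\label{right}
[\zeta_0,b\zeta_1]=\mu(\zeta_0,\zeta_1,b\xi)\qquad(\zeta_0,\zeta_1\in\T).
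\end{equation}
By invariance, \eqref{right} also holds for $b_t=U_tbU_{-t}$. So it holds for $b'=\int f(t-t_0)b_t\,dt$, where $f$ is the Gaussian with $\int f(t)s^{it}dt=g(s)$. Now $\zeta_2=b'\xi$ belongs to $\T$, and \eqref{cyc} gives $[\zeta_0,b'\zeta_1]=\mu(D^{-1}\zeta_2,\zeta_0,\zeta_1)$. Both sides are continuous in $\zeta_1\in H$. Taking $\zeta_1=a\xi$ with $a\in A$ and using \eqref{move}, we find
$$[\zeta_0,b'a\xi]=\lim_j\phi(x_0^jax_2^j)=[\zeta_0,ab'\xi].$$
Hence $b'a\xi=ab'\xi$ for all $a\in A$, that is, $b'\in A'$. The translates of $f$ span a dense subspace of $L^1(\mathbb R)$, so $b_t\in A'$ for all $t$. Finally $A=A''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mod}]
The state $\phi=E|_M$ is the only normal state of $M$ centralized by $R$. So an automorphism $\alpha$ of $M$ fixing $R$ pointwise preserves $\phi$. Its unitary $V_\alpha:x\xi\mapsto\alpha(x)\xi$ commutes with $R$, $J$ and $\Delta^{it}$. If $\|V_\alpha-1\|<1$, then $\|\alpha-\id\|<2$, so $\alpha$ is inner by \cite{KR}. As $R'\cap M=\C$, we get
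\begin{equation}\label{discrete}
\|V_\alpha-1\|<1\ \Longrightarrow\ \alpha=\id.
\end{equation}

By Propositions \ref{P:bip} and \ref{P:tomita}, $U_t$ is near a unitary which moves $M$ by $O(\eps)$. Theorem \ref{T:KK} gives a unitary $w=U_t+o(1)$ normalizing $M$. Let $v\in M$ be the polar part of a $w^*$-limit of the averages of $u(wu^*w^*)$, $u\in\Gamma_k$. Then $v=1+o(1)$, and $\alpha_t=\Ad(vw)|_M$ fixes $R$. Put $V_t=V_{\alpha_t}$. The unitary $V_t^*vw\in M'$ commutes with the unitaries of $JRJ$ up to $o(1)$, and fixes $\xi$ up to $o(1)$. Averaging over $JRJ$ shows that it is $1+o(1)$. Hence $V_t=U_t+o(1)$ uniformly in $t$, and \eqref{discrete} shows that $(V_t)$ is a group.

Let $S$ be the average of $V_tU_{-t}$ for an invariant mean on the discrete group $\mathbb R$. Then $S=1+o(1)$, $V_t=SU_tS^{-1}$, and $S$ commutes with $R$ and $JRJ$. We have $S\xi=\xi$. Also $S^*\xi=\xi$, because $\xi$ spans the $R$-central vectors of $H$. So $(SAS^{-1},M)$ is an $o(1)$-pair in standard position, with modular operator $SDS^{-1}$. We may therefore assume that $D^{it}=V_t$. It remains to prove that $D=\Delta$, which gives both assertions.

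The positive operators $D$ and $\Delta$ commute. Let $\zeta$ be a unit vector in the joint spectral subspace where $\lambda\le D\le2\lambda$ and $\Delta\ge L\lambda$. By \eqref{res}, $\|\zeta^\sharp\|\lesssim\sqrt\lambda$. By Lemma \ref{L:sim}, there is $y\in M$ with $\|y\xi-\zeta\|\le1/2$ and $\|\Delta^{1/2}y\xi\|\lesssim\sqrt\lambda$. So $L\lesssim1$, which means that $\Delta\lesssim D$. Conjugating by $J$ gives $\Delta^{-1}\lesssim D^{-1}$. Hence $V_t\Delta^{-it}$ is norm continuous in $t$, and it is trivial by \eqref{discrete}.
\end{proof}

\section{Neighbors of a finite algebra}\label{S:fin}

We turn to Step 3.

\begin{theorem}\label{T:fin}
If $(A,M)$ is an $\eps$-pair and $M$ is a finite von Neumann algebra, then $s(A,M)=o(1)$.
\end{theorem}

Matrix algebras are covered by Lemma \ref{L:basic}(iii). By Lemmas \ref{L:factors} and \ref{L:standard} and Theorem \ref{T:mod}, we may assume throughout this section that $M$ is a II$_1$ factor, that the pair is in standard position, and that $\phi$ is a trace on $A$.

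Let $\D=(JRJ)'$, and put $\tau=\phi\otimes\operatorname{Tr}$ on matrices over $\D$. The seminorms $|\cdot|_c$ and $|\cdot|_r$ now refer to $\tau$. By Lemma \ref{L:sim} with $Y=M$, they are uniformly equivalent on matrices over $A$. The letter $q$ always denotes a projection in some $\Mn(R)$, and $X_q=q\Mn(X)q$. The results of Section \ref{S:L2} apply to $A_q$, with constants independent of $q$.

\subsection{Dimension and determinant}
Let $W$ be an $A$-subspace and $e$ an idempotent over $A$ with range $W$. The number $\dim W=\tau(e)$ does not depend on $e$. Choose $e$ near $P_W$, hence near a projection $p$ over $M$. There is a partial isometry over $M$ from some $q$ onto $p$. Approximating it and its adjoint, we get a matrix $z=ezq$ over $A$ which maps $qH^n$ onto $W$, is near an isometry, and has an inverse over $A$. In particular,
$$\dim W=\tau(q)=\tau(p)\ge0,$$
with equality only if $W=0$. If $W\subset qH^n$, we can apply this to $e\in A_q$ and to $q-e$. It follows that
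\begin{equation}\label{straight}
W=yq_1H^n\quad\text{for some }y\in GL(A_q)\text{ near a unitary},
\end{equation}
where $q_1\le q$ is any projection over $R$ of trace $\dim W$.

As $\tau$ is real on $K_0(A)$, the construction of P. de la Harpe and G. Skandalis \cite{HS} gives a real valued homomorphism
$$L(x)=\Re\int_0^1\tau(\gamma'(t)\gamma(t)^{-1})\,dt$$
on the identity component of $GL_\infty(A)$. It does not depend on the path $\gamma$ from $1$ to $x$. For $x\in GL(A_q)$, we write $L(x)$ for $L(x+1-q)$.

\begin{lemma}\label{L:det}
The group $GL(A_q)$ is connected. If $x\in GL(A_q)$ and $|x|_c^2\le\tau(q)$, then $L(x)\lesssim\tau(q)$.
\end{lemma}

\begin{proof}
If $\|x^{\pm1}\|\le10$, then $x$ is near an invertible element of $M_q$. Using the polar decomposition of the latter, we write $x$ as a product of three exponentials of elements of $A_q$ of norm $O(1)$. So $|L(x)|\lesssim\tau(q)$.

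Next, suppose that $\Lambda=\|x^{-1}\|>1$. Put $y=x^{-1}/\Lambda$ and $x'=x(1+yy^\dagger)=x+y^\dagger/\Lambda$. Then $\|x'^{-1}\|\le2\Lambda/3$. For $0\le t\le1$,
$$\frac d{dt}L(1+tyy^\dagger)=\Re\tau\big(y^\dagger(1+tyy^\dagger)^{-1}y\big)\ge(\tfrac12-O(\delta))|y|_c^2\ge0.$$
Starting from a contraction $x$, finitely many such steps lead to the first case, and none of them decreases $L$. Hence $GL(A_q)$ is connected, and $L(x)\le\tau(q)(O(1)+\log\|x\|)$ for every $x\in GL(A_q)$.

Fix $K\ge1$. Let $\ell$ be the supremum of $L(x)/\tau(q)$ over all $q\ne0$ and all $x\in GL(A_q)$ with $|x|_c^2\le\tau(q)$ and $\|x\|\le K$. We have just seen that $\ell$ is finite. For such an $x$, Lemma \ref{L:graph}(i) gives $h\in A_q$ near $(1+x^*x/100)^{-1}$ with $\|xh\|\le20$. It is near a positive contraction of $M_q$ of trace at least $\frac9{10}\tau(q)$. So $h$ is bounded below by $1/3$ on an $A$-subspace of dimension $\tau(q)/2$. Its image $W$ is an $A$-subspace of the same dimension, and $\|x|_W\|\le60$.

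Apply \eqref{straight} to $W$ and $xW$. This gives $y,y'$ near unitaries such that
$$y'^{-1}xy=\begin{pmatrix}x_1&*\\0&x_2\end{pmatrix},\qquad\|x_1\|\lesssim1,\quad\|x_2\|\le2K,\quad|x_2|_c^2\lesssim\tau(q).$$
A fixed multiple of $x_2$ is among the elements defining $\ell$. Hence $\ell\le O(1)+\ell/2$, and $\ell$ is bounded independently of $K$.
\end{proof}

\subsection{Volumes and traces}
A \emph{metric} on $q$ is a positive invertible $T\in\D_q$. If $q=q_1+q_2$, its \emph{restriction} is $T_1=q_1Tq_1$ and its \emph{quotient} is $T_2=(q_2T^{-1}q_2)^{-1}$. For an $A$-subspace $W\subset qH^n$, define $G_W(T)$ by
$$\langle G_W(T)\eta,\eta\rangle=\inf_{w\in W}\langle T(\eta+w),\eta+w\rangle.$$
For $W=q_1H^n$ this is $T_2$. The general case reduces to this one by \eqref{straight}, since $y^*G_{yW}(T)y=G_W(y^*Ty)$. We identify metrics conjugate by a partial isometry over $R$. Put
\begin{align*}
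V^0(T)&=\inf_{x\in GL(A_q)}\big(\tau(x^*Tx)-2L(x)\big),\\
V_*^0(T)&=\inf_{x\in GL(A_q)}\big(\tau(xT^{-1}x^*)-2L(x)\big).
\end{align*}
Take $x$ upper triangular and minimize over its off-diagonal entry. Since $A\xi$ and $A^*\xi$ are dense in $H$, we get $V^0(T)\le V^0(T_1)+V^0(T_2)$, and the same for $V_*^0$. So we can define
$$V(T)=\lim_m\frac{V^0(T^{\oplus m})}m=\inf_m\frac{V^0(T^{\oplus m})}m,$$
and likewise $V_*$. These numbers are finite by Lemma \ref{L:det}. The function $V$ is increasing and concave. For $y\in GL(A_q)$ we have
\begin{gather}
V(y^*Ty)=V(T)+2L(y),\qquad V_*(y^*Ty)=V_*(T)-2L(y),\label{cov}\\
V(T)\le V(T_1)+V(T_2),\qquad V_*(T)\le V_*(T_1)+V_*(T_2).\label{sub}
\end{gather}
In particular $V(cT)=V(T)+\tau(q)\log c$ for $c>0$, so $V$ is uniformly continuous on sets of metrics bounded above and below.

Call a metric \emph{admissible} if $T=x^*P_W^\perp x$ for a matrix $x=xq$ over $A$ and an $A$-subspace $W$. Let $e$ be an idempotent over $A$ onto $W$, near $P_W$. Then $(1-e)x$ has a left inverse $s$ over $A$, so $W'=W+\ran x$ is the range of the idempotent $e+(1-e)xs(1-e)$. Applying this remark to $xq_1$, we see that quotients of admissible metrics are admissible. The same is clear for restrictions, direct sums and $T\mapsto y^*Ty$.

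Let $e'$ be an idempotent over $A$ onto $W'$, near $P_{W'}$. Then $(1-e)e'$ is an idempotent near $P_{W'}-P_W$, with the same range as $(1-e)x$. Choose $z$ over $A$, near an isometry, mapping $qH^n$ onto this range. With $y=sz\in GL(A_q)$, we have $P_W^\perp xy=P_W^\perp z$. Hence
\begin{equation}\label{normal}
y^*Ty=q+O(\eps).
\end{equation}

By \eqref{cov} and \eqref{normal}, the supremum $\kappa$ of $(V(T)+V_*(T))/\tau(q)$ over all admissible metrics is finite. Define the \emph{defect}
$$\df(T)=\kappa\tau(q)-V(T)-V_*(T)\ge0.$$
It is invariant under $T\mapsto y^*Ty$, and $\df(T^{\oplus m})=m\df(T)$. By \eqref{sub},
\begin{equation}\label{defect}
\df(T_1)+\df(T_2)\le\df(T),\qquad0\le V(T_1)+V(T_2)-V(T)\le\df(T).
\end{equation}
So a small defect makes $V$ almost additive on all subquotients. We now deduce the existence of a trace from this additivity.

\begin{proposition}\label{P:trace}
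Let $\E$ be a $C^*$-ultrapower of $\D$. There is a positive $\bT=1+O(\eps)$ in $\E$ such that $C^*(\bT^{1/2}A\bT^{-1/2})$ has a tracial state.
\end{proposition}

\begin{proof}
Take an admissible metric with $\df(T)/\tau(q)$ small. Amplify it so that $\tau(q)\ge1$, and cut $q$ into pieces of trace $1$ and a smaller remainder. By \eqref{defect}, one of the subquotients of trace $1$ has small defect. Using \eqref{normal}, we get admissible metrics $T^k=1+O(\eps)$ on $q=1$ with $\df(T^k)\to0$. Let $\bT=(T^k)\in\E$.

Extend $V$, restrictions, quotients and $G_W$ to the positive invertible elements of $\E_q$. Call such an element \emph{extremal} if it is represented by admissible metrics with defects tending to $0$. By \eqref{defect}, extremality passes to amplifications, restrictions, quotients and $X\mapsto y^*Xy$. It therefore passes from $X$ to $X+\sum_{j=1}^mt_jG_{W_j}(X)$, for $t_j>0$. Indeed, this is the restriction to the diagonal of a rescaled quotient of $X^{\oplus(m+1)}$. For extremal $X$ we have $V(X)=V(X_1)+V(X_2)$, and consequently
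\begin{equation}\label{scale}
V(X+tG_W(X))=V(X)+(\tau(q)-\dim W)\log(1+t)\qquad(t\ge0).
\end{equation}

\emph{A directional derivative.} For an $A$-subspace $W\subset H^n$, put
$$G_W=G_W(\bT^{\oplus n}),\qquad g_W=\frac1n\sum_j(G_W)_{jj},\qquad d_W=1-\frac{\dim W}n.$$
Then $g_W^{\oplus n}=n^{-2}\sum_uG_{uW}$, where $u$ runs over the $n^2$ Weyl unitaries of $\Mn$. Add the terms $tn^{-2}G_{uW}$ to $\bT^{\oplus n}$ one at a time. Each intermediate sum $X$ is extremal and lies between $\bT^{\oplus n}$ and $(1+t)\bT^{\oplus n}$. So $(1+t)^{-1}G_{uW}(X)\le G_{uW}\le G_{uW}(X)$. By \eqref{scale} and monotonicity, each step increases $V$ by $(1+O(t))td_W/n$. Hence $\bT+tg_W$ is extremal, and
\begin{equation}\label{der}
V(\bT+tg_W)=V(\bT)+td_W+O(t^2).
\end{equation}

A \emph{supergradient} at $X$ is a bounded hermitian functional $F$ with $V(Y)\le V(X)+F(Y-X)$ for all $Y$. Supergradients exist by concavity. They are positive and satisfy $F(X)=\tau(q)$. By \eqref{der}, a supergradient at $\bT$ satisfies $F(g_W)\ge d_W$. Call it \emph{tight} if equality holds for all $W$.

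\emph{Existence of tight supergradients.} Fix an idempotent $e\in A$. For positive invertible $X\in\E$, let $Q_X$ be the idempotent with the same range as $e$ such that $XQ_X=Q_X^*X$. If $X$ is extremal, we claim that there is a supergradient $F$ at $X$ with
\begin{equation}\label{central}
F(Q_X^*Y(1-Q_X))=0\qquad(Y\in\E).
\end{equation}
By \eqref{straight} and \eqref{cov}, we may assume $e=q_1$. Put $r=1-Q_X$. Then $Y_2\le r^*Yr$ for positive invertible $Y$, with equality for $Y=X$. Let $F_j$ be a supergradient at $X_j$. By \eqref{sub} and extremality, $F(Y)=F_1(q_1Yq_1)+F_2(r^*Yr)$ is a supergradient at $X$, and it satisfies \eqref{central}.

For $X=\bT+tg_W$, this $F$ satisfies $tF(g_W)\le V(X)-V(\bT)$. Let $t\to0$ and use \eqref{der}. We obtain a supergradient at $\bT$ satisfying \eqref{central} and $F(g_W)=d_W$. If $W$ is a finite direct sum, equality follows for each summand. By compactness, there is a tight supergradient satisfying \eqref{central}.

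\emph{Uniqueness.} Let $F,F'$ be tight. By \eqref{sub}, $V(Y)\le\sum_jV(Y_{jj})$. For $Y=\bT^{\oplus n}+tG_W$, \eqref{scale} gives
$$nd_W\log(1+t)\le tF((G_W)_{11})+t\sum_{j>1}F'((G_W)_{jj}).$$
Letting $t\to0$, we get $F'((G_W)_{11})\le F((G_W)_{11})$. By symmetry there is equality.

Put $\pi(x)=\bT^{1/2}x\bT^{-1/2}$. We have shown that the states $f=F(\bT^{1/2}\cdot\bT^{1/2})$, for $F$ tight, agree on the $(1,1)$ entries of the range projections of all idempotents over $\pi(A)$. Conjugating by scalar unitaries, they agree on all entries. Using graphs and expanding $(1+t^2X^*X)^{-1}$, they agree on the entries of $(X^*X)^k$ for every matrix $X$ over $\pi(A)$. If $X$ is bidiagonal with $X_{jj}=a_j$ and $X_{j,j+1}=b_j$, the $(1,k+1)$ entry is $a_1^*b_1\cdots a_k^*b_k$. So these states have the same restriction $f$ to $C^*(\pi(A))$.

By \eqref{central}, the centralizer of $f$ contains the range projections $P$ and $P'$ of $\pi(e)$ and $1-\pi(e)$, for every idempotent $e\in A$. So it contains $\pi(e)=P(P+P')^{-1}$. As $A$ contains $\mathbb M_2$ unitally, it is generated by its idempotents. Hence $f$ is a trace.
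\end{proof}

\subsection{The involution}
A \emph{tracial model} of $A$ is a homomorphism $\rho$ from $A$ to a von Neumann algebra $N$ with a faithful normal tracial state $f$, such that $\|\rho\|_{cb}\le1+O(\eps)$ and the norm closure of $\rho(A)$ is $O(\eps)$-selfadjoint. Such a model exists by Proposition \ref{P:trace} and Lemma \ref{L:graph}(iv).

\begin{lemma}\label{L:model}
A tracial model is $w^*$-continuous and injective, it has $w^*$-closed range, and $\|\rho^{-1}\|_{cb}\le1+O(\eps)$.
\end{lemma}

\begin{proof}
The bounded trace $f\circ\rho$ equals $\tau$ on $R$, hence on all idempotents over $A$. So $\|\rho(e)\|_2^2\le\|\rho(e)\|^2\tau(e)$, and $\rho(e)\ne0$ if $e\ne0$.

Let $x$ be a matrix of norm $1$ over $A$. Using a spectral projection of an approximant over $M$, we find over $A$ an idempotent $e\ne0$ near a projection, and $x'$ near $x^*$, such that $x'xe$ is near $e$. Hence $\|\rho(x)\|\ge1-O(\eps)$.

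Let $\theta$ be the upper limit of $\|\rho(x)\|_2$ as $|x|_c\to0$ in the unit ball of $A$. Take $y\in M$ approximating $x$ as in Lemma \ref{L:sim}. Let $e\in A$ be an idempotent near the spectral projection of $|y|$ for $(\delta,\infty)$. Then $\tau(e)\to0$, so $\|\rho(xe)\|_2\to0$. Also $\|x(1-e)\|\lesssim\delta$ and $|x(1-e)|_c\to0$. Hence $\theta\lesssim\delta\theta$, and $\theta=0$. This gives $w^*$-continuity. The range is $w^*$-closed by the Krein--Smulian theorem.
\end{proof}

The last argument is related to the double ergodicity of Poisson boundaries (see \cite{DP}).

\begin{proof}[Proof of Theorem \ref{T:fin}]
We construct a surjective tracial model. Start with any model $\rho$. Conjugating by the square root of a $w^*$-limit of the averages of $\rho(u)^*\rho(u)$, $u\in\Gamma_k$, we make $\rho$ a $*$-homomorphism on $R$. Identify $A$ with $\rho(A)\subset N$. Section \ref{S:L2} applies to $(N,f)$. Here $E$ is the trace preserving expectation onto $Q=R'\cap N$, and $E_k\to E$ strongly on $L^2(N)$.

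\emph{Normalization.} Let $(x_m)$ be a sequence with $w^*$-dense span in $A$, such that $x_1$ is a nonzero scalar and $\sum\|x_m\|^2<\infty$. Define
$$\Theta(T)=E\Big(\sum_mx_m^*Tx_m\Big)\qquad(T\in Q).$$
Each $\Theta^n(1)$ is a strong limit of elements $E(w^*w)$, with $w$ a column over $A$. By Lemma \ref{L:gram}, $\Theta^n(1)=c_n(1+O(\eps))$ for scalars $c_n>0$, uniformly in $n$. Then $\log c_n$ is additive up to $O(\eps)$, so it is within $O(\eps)$ of a linear function of $n$. Rescaling the $x_m$, we get $\Theta^n(1)=1+O(\eps)$ for all $n$. A cluster point of the Ces\`aro means is a positive fixed point $T=1+O(\eps)$. After conjugating the model by $T^{1/2}$, we have $\Theta(1)=1$. Replace $N$ by the von Neumann algebra generated by $A$.

We may also assume that $N$ is a factor. Indeed, compose the center valued trace with a character $\chi$ of the center. For almost every $\chi$, the resulting trace $f_\chi$ is factorial on the separable $C^*$-algebra generated by the $x_m$, and $E_k(\sum x_m^*x_m)\to1$ in its $2$-norm. The GNS representation of $f_\chi|_{C^*(A)}$ is a tracial model. By Lemma \ref{L:model}, $A$ and the $x_m$ generate the same von Neumann algebra in it, which is therefore a factor.

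Write $f(\Theta^n(T))=f(h_nT)$ with $h_n\in Q$. By Lemma \ref{L:gram} for $A^*$, $h_n=1+O(\eps)$. By the Schwarz inequality, $\Theta$ is power bounded on $L^2(Q)$. The Ces\`aro means of $h_n$ converge in $L^2$ to some $h=1+O(\eps)$, and $f(h\,\cdot)$ is a faithful invariant state. So a fixed point $T\in Q$ satisfies $\Theta(T^*T)=T^*T$, whence $\sum_mE([T,x_m]^*[T,x_m])=0$. The same holds for $T^*$, so $T$ is central in $N$, hence scalar. The mean ergodic theorem now gives
\begin{equation}\label{erg}
\frac1n\sum_{j<n}\Theta^j(\gamma)\longrightarrow f(h\gamma)1\qquad(\gamma\in L^2(Q)).
\end{equation}

\emph{Surjectivity.} Let $\zeta\in L^2(N)$ satisfy $f(\zeta A)=0$. Fix $m_0$, and put $\gamma=E(x_{m_0}^*\zeta)$ and $c=f(h\gamma)$. Consider the family of random words
$$w=(x_{m_1}u_1x_{m_2}\cdots u_{n-1}x_{m_n})_{m_1,\dots,m_n},$$
with $u_j$ independent and uniform in $\Gamma_k$. Let $w_j$ be obtained by replacing the letter $x_{m_j}$ by $\zeta$ if $m_j=m_0$, and by $0$ otherwise. Put $w'=\frac1n\sum_jw_j$. We use the inner product $\langle w',w\rangle=\sum\Ex f(w^*w')$, summed over the indices.

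As $k\to\infty$, we have $\|w\|\to1$, $\|w_j\|^2\to f(h_{n-j}\zeta^*\zeta)$ and, for $j<l$,
$$\langle w_j,w\rangle\to f(h_{n-j}\gamma),\qquad\langle w_j,w_l\rangle\to f\big(h_{n-l}\zeta^*\Theta^{l-j-1}(\gamma)x_{m_0}\big).$$
Now let $n\to\infty$. Summing first over $j$ with \eqref{erg}, and then over $l$, we get $\langle w',w\rangle\to c$ and $\|w'\|\to|c|$.

On the other hand, every value of $w'$ lies in the span of $A\zeta A$, so it annihilates $A$. Hence, for the values of $w$ and $w'$,
$$|f(w^*w')|=|f((w^*-w^\dagger)w')|\le\delta\|w\|_2\|w'\|_2.$$
It follows that $|c|\le\delta|c|$, so $c=0$.

Thus $hx_m^*$ belongs to the $L^2$-closure $[A]$ of $A$, for all $m$. For $m=1$ this gives $h=E(h)\in E([A])=\C$. So $[A]$ is a selfadjoint $A$-bimodule, and $[A]=L^2(N)$. Every contraction $y\in N$ is therefore an $L^2$-limit of elements of $A$. Their graph projections converge in $L^2$ to the graph projection $P$ of $y$. So $P$ is near $A$, and so is $y=P_{21}P_{11}^{-1}$. By Riesz's lemma, $A=N$.

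Finally, $\rho^{-1}:N\to\B(H)$ is a homomorphism of cb-norm $1+O(\eps)$. By \cite{H1}, it is conjugate to a $*$-homomorphism by a positive operator $S$ with $\|S\|\|S^{-1}\|\le1+O(\eps)$. So $SAS^{-1}$ is a von Neumann algebra at distance $O(\eps)$ from $M$, and Theorem \ref{T:KK} concludes.
\end{proof}

\section{Proof of the main theorem}

\begin{proposition}\label{P:qual}
If $(A,M)$ is an $\eps$-pair in standard position, then $s(A,M)=o(1)$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:mod}, we may assume that $A$ is invariant under $\sigma_t=\Ad\Delta^{it}$. Let $G$ be the discrete group of dyadic rationals. The crossed product $\widehat M=M\rtimes_\sigma G$ is the fixed point algebra of $M\bar\otimes\B(\ell^2G)$ under the tensor product of $\sigma$ with conjugation by the right regular representation. It contains the group algebra $1\otimes L(G)$ and the elements $\iota(x)=\sum_g\sigma_{-g}(x)\otimes e_{gg}$, $x\in M$. Let $\widehat A$ be the corresponding fixed point algebra of $A\bar\otimes\B(\ell^2G)$. Approximating finite sections and averaging over $G$, we see that $(\widehat A,\widehat M)$ is an $o(1)$-pair.

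Haagerup's reduction theorem \cite[Theorem 2.1 and its proof]{HJX} gives selfadjoint elements $a_n\in1\otimes L(G)$ with the following properties. The fixed point algebra $N_n$ of the one-parameter group $\Ad(e^{-ita_n}(\Delta^{it}\otimes1))$ on $\widehat M$ is finite, and there are conditional expectations $\Phi_n:\widehat M\to N_n$ converging to the identity in the point-$w^*$ topology.

These groups preserve $\widehat A$. Let $A_n\subset\widehat A$ be the fixed point algebras. By averaging, $(A_n,N_n)$ is an $o(1)$-pair. Theorem \ref{T:fin} gives linear maps $\Psi_n:N_n\to A_n$ with $\|\Psi_n-\id\|_{cb}=o(1)$, uniformly in $n$. Consider the map sending $x\in M$ to the $(0,0)$ entry of $\Psi_n\Phi_n(\iota(x))$, which lies in $A$. A point-$w^*$ cluster point of these maps is within $o(1)$ of the identity in cb-norm. Lemma \ref{L:basic}(ii) applies.
\end{proof}

This estimate improves itself.

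\begin{proposition}\label{P:lin}
If $(A,M)$ is an $\eps$-pair in standard position, then $s(A,M)\lesssim\eps$.
\end{proposition}

\begin{proof}
By Proposition \ref{P:qual}, there is a spatial isomorphism $\pi:M\to A$ with $\theta=\|\pi-\id\|_{cb}=o(1)$. Conjugating by a $w^*$-limit of the averages of $u\pi(u)^{-1}$, $u\in\Gamma_k$, we may assume that $\pi$ fixes $R$. For columns $x,y$ over $M$, put
$$Q(x,y)=\phi\big(y^*(\pi(x)-x)\big).$$
Let $c\le\theta$ be the supremum of $|Q(x,x)|$ over all isometric columns.

If $x$ is isometric, $x^*\pi(x)$ is near $M$, so $E(x^*\pi(x))=1+Q(x,x)+O(\eps)$. The column $w_k=|\Gamma_k|^{-1/2}(x_iux_j)_{i,j,u\in\Gamma_k}$ is isometric, and
$$\lim_k\,(1+Q(w_k,w_k))=(1+Q(x,x))^2+O(\eps).$$
Hence $2c-c^2\le c+O(\eps)$. As $c\le\theta\le1/2$, we get $c\lesssim\eps$.

If $x$ is a contractive column, complete $|\Gamma_k|^{-1/2}(xu)_{u\in\Gamma_k}$ to an isometric column by adding the entry $h_k=(1-E_k(x^*x))^{1/2}$. This gives $|Q(x,x)+Q(h_k,h_k)|\le c$. As $h_k$ tends strongly to a scalar, $Q(h_k,h_k)\to0$. By polarization, $|Q(x,y)|\lesssim\eps\|x\|\|y\|$. Taking $y$ near $\pi(x)-x$, we obtain
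\begin{equation}\label{col}
\|(\pi(x)-x)\xi\|^2\lesssim\eps(\theta+\eps)
\end{equation}
for every contractive column $x$.

Finally, let $x\in\Mn(M)$ be a contraction, and let $y$ over $M$ be near $z=\pi(x)-x$. After replacing $x$ and $y$ by direct sums of copies of themselves, the spectral projection of $|y|$ for $[\|y\|-\eps,\|y\|]$ contains the range of an isometric column $v$ over $M$. Then $\|zv\xi\|\ge\|z\|-O(\eps)$. But
$$zv=(\pi(xv)-xv)-\pi(x)(\pi(v)-v).$$
By \eqref{col}, $\theta\lesssim\eps+\sqrt{\eps(\theta+\eps)}$. So $\theta\lesssim\eps$, and Lemma \ref{L:basic}(ii) concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume that $\eps=d(A,M)>0$. By Lemma \ref{L:cb}, $(A,M)$ is an $O(\eps)$-pair. By Proposition \ref{P:lin} and Lemma \ref{L:standard}, $s\lesssim\eps$ for all $O(\eps)$-pairs whose second member is a factor on a separable space. Lemma \ref{L:factors} then gives $s(A,M)\lesssim\eps$.
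\end{proof}

Close $C^*$-algebras need not be isomorphic \cite{CC}, so Theorem \ref{T:main} fails for $C^*$-algebras. It does apply to their biduals.

\begin{corollary}
Let $B\subset\B(H)$ be a unital $C^*$-algebra and $A\subset\B(H)$ a unital operator algebra with $d(A,B)<\gamma_0$. Then $A^{**}$ is completely boundedly isomorphic, as a dual algebra, to the von Neumann algebra $B^{**}$.
\end{corollary}

\begin{proof}
In the universal representation of $C^*(A\cup B)$, the $w^*$-closures of $A$ and $B$ are their biduals. By Goldstine's theorem their distance is at most $d(A,B)$, so Theorem \ref{T:main} applies.
\end{proof}

\begin{remark}
Unlike Theorem \ref{T:R}, our proof gives no numerical value for the constants. It also does not place $S$ in the $w^*$-closed algebra generated by $A\cup M$, as is done in \cite{R}. We do not know whether $M$ can be dispensed with, that is, whether every $w^*$-closed $\eps$-selfadjoint algebra is similar to a von Neumann algebra when $\eps$ is small. This would be a perturbative case of Gifford's conjecture on algebras with the complete reduction property \cite{G}.
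\end{remark}

\end{document}
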